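\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbf A}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathfrak B}
\newcommand{\p}{\mathfrak p}
\newcommand{\HH}{\mathrm H}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\cores}{cores}

\title{Rational points on quartic del Pezzo surfaces via genus 2 curves over the ground field}
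\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the Brauer--Manin obstruction is the only obstruction to the Hasse principle for all quartic del Pezzo surfaces over a number field $k$, assuming that genus 2 Jacobians over $k$ of $2^\infty$-Selmer corank one have positive rank. Nothing is assumed about extensions of $k$, the characteristic polynomial or the Brauer group. The same assumption gives the Hasse principle for smooth intersections of two quadrics in $\PP^n_k$, $n\geq5$.
\end{abstract}

{\small\tableofcontents}

\section*{Introduction}

Colliot-Th\'el\`ene and Sansuc conjectured that the rational points of a smooth, projective, geometrically rational surface $X$ over a number field $k$ are dense in the Brauer--Manin set $X(\bA_k)^{\Br}$. For a quartic del Pezzo surface, Salberger and Skorobogatov \cite{SS91} proved this when $X(k)\neq\emptyset$. The remaining problem is to find one rational point.

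Wittenberg \cite{Wit07} proved the Hasse principle for many quartic del Pezzo surfaces, assuming Schinzel's Hypothesis and finiteness of Tate--Shafarevich groups of elliptic curves over number fields. Morgan and Skorobogatov \cite{MS} avoided Schinzel's Hypothesis by using Kummer surfaces. Their Theorem A covers surfaces with trivial Brauer group whose characteristic polynomial is irreducible or completely split. It assumes finiteness of the $2$-primary Tate--Shafarevich groups of genus 2 Jacobians over \emph{every finite extension} of $k$. They dispense with the extensions only for split polynomials over $\Q$ \cite[Remark 3.11]{MS}, and they announce work of Lyczak and Morgan on some cases with non-trivial Brauer group. More recently, Colliot-Th\'el\`ene and Skorobogatov \cite{CTS26} obtained unconditional results for certain explicit families over $\Q$.

We treat all quartic del Pezzo surfaces, under the following hypothesis on $k$ alone.

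\medskip
\noindent\textbf{Hypothesis $(\mathrm R_k)$.} \emph{If $J$ is the Jacobian of a genus $2$ curve over $k$ and the Selmer group $\Sel_{2^\infty}(J)$ has corank $1$, then $J(k)$ is infinite.}
\medskip

This holds if the $2$-primary Tate--Shafarevich groups of these Jacobians over $k$ are finite. Hence the next theorem contains \cite[Theorem A]{MS}.

\begin{thmA}
Let $k$ be a number field satisfying $(\mathrm R_k)$. Then $X(k)$ is dense in $X(\bA_k)^{\Br}$ for every quartic del Pezzo surface $X$ over $k$.
\end{thmA}

Taking hyperplane sections gives the following consequence.

\begin{thmB}
Let $k$ be a number field satisfying $(\mathrm R_k)$. Then every smooth complete intersection of two quadrics in $\PP^n_k$, $n\ge5$, satisfies the Hasse principle.
\end{thmB}

The case of interest is $n=5$, since the conclusion is known unconditionally for $n\ge7$ by \cite{HB18} and for $n=6$ by \cite{P6}. We have not been able to remove $(\mathrm R_k)$, so we do not prove the conjecture itself. The hypothesis is applied to a single curve, supplied by the following unconditional result.

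\begin{thmC}
Let $X$ be a quartic del Pezzo surface over a number field $k$, with $X(\bA_k)^{\Br}\ne\emptyset$ and with no line defined over $k$. There are a genus $2$ Jacobian $J$ over $k$, a $2$-covering $Y$ of $J$ and a dominant rational map $Y\dashrightarrow X$ such that $\Sel_{2^\infty}(J)$ has corank $1$ and the class of $Y$ is the element of order $2$ in its maximal divisible subgroup. In particular, $Y(k)\neq\emptyset$ if and only if $J(k)$ is infinite.
\end{thmC}

As in \cite{MS}, which builds on \cite{S10}, we use the curves $y^2=d(t-b)P(t)$, where $P$ is the characteristic polynomial of $X$. We choose $b$ and $d$ in a different way.

In \cite{MS} the parameter $b$ comes from a fibration theorem for zero-cycles, so it lies in an extension of $k$. We find it in $k$ by using a universal torsor over $X$. This torsor is an $8$-dimensional cone in a $16$-dimensional vector space, and a general vector is a sum of two of its points in exactly one way. We were led to this property by the rationality theorem of Tschinkel and Zhang \cite{TZ} for these torsors. We include a short proof and claim no priority for it.

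To choose $d$ for an arbitrary Galois action on $J[2]$, we twist by many primes at once and average over their mutual residue symbols. Averaging of this kind goes back to Heath-Brown \cite{HB93} and Swinnerton-Dyer \cite{SD08}, and was developed for general Galois modules by Smith \cite{Smi}. Selmer classes coming from $\Br(X)$ can survive this step. We handle them by varying the Cassels--Tate pairing, following Harpaz \cite{Har19} and \cite[\S4]{MS}.

Section \ref{S1} fixes notation and collects local facts. Section \ref{S2} deals with the geometry of universal torsors. In Section \ref{S3} we construct $b$ and deduce the three theorems from Theorem \ref{twist}, a statement about quadratic twists which is proved in Section \ref{S4}.

\section{Preliminaries}\label{S1}

\subsection{Algebraic notation}

Throughout, $k$ is a number field and $\Gamma=\Gal(\bar k/k)$. For an extension $K\subset\bar k$ we put $\Gamma_K=\Gal(\bar k/K)$.

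Let $P\in k[t]$ be monic and separable of degree $5$, and let $A=k[t]/(P)=k[\theta]$. Let $G$ be the $\Gamma$-module of vectors $v=(v_\rho)\in\F_2^5$ with sum zero, indexed by the roots $\rho$ of $P$. The form $v\cdot v'=\sum v_\rho v'_\rho$ on $G$ is alternating and non-degenerate. Let $e_\rho\in G$ be the vector whose only zero coordinate is at $\rho$, so that $v\cdot e_\rho=v_\rho$. The group $\HH^1(k,G)$ is the subgroup of classes of square norm in $A^\times/A^{\times2}$, and similarly over any extension of $k$. For a class $\eta$ we write $\eta(\rho)$ for its value at $\theta=\rho$, which is defined up to squares.

Every quartic del Pezzo surface $X\subset\PP(A)$ is given, for some $P$ and some $\delta\in A^\times$ of square norm, by
\[
\Phi_0(u,u)=\Phi_1(u,u)=0,\qquad \Phi_i(u,u')=\Tr_{A/k}\big(\theta^i\delta uu'/P'(\theta)\big),
\]
see \cite{S10} or \cite[\S2.1]{MS}. By Euler's identities, these equations say that $\delta u^2=q_u(\theta)$ for a polynomial $q_u$ of degree at most $2$. Let $Q_b$ be the quadric $b\Phi_0-\Phi_1=0$. The group $G$ acts on $X$ by changing signs, and permutes the $16$ lines simply transitively. If $\delta$ is a square then $X$ contains a $k$-line, so \emph{we assume that $\delta\ne0$ in $\HH^1(k,G)$}.

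Let $\B\subset\HH^1(k,G)$ be the group of classes which, in each field factor of $A$, are equal to $1$ or to $\delta$ modulo squares. By \cite[Proposition 2.1]{MS}, $\B/\langle\delta\rangle\cong\HH^1(k,\Pic X_{\bar k})$. This group has order at most $4$ \cite{SD93}, so $\dim\B\le3$.

\subsection{Curves of genus 2}

For $P(b)\ne0$ and $d\ne0$, let $J=J_{b,d}$ be the Jacobian of the curve
\[
C\colon\quad y^2=d(t-b)P(t).
\]
We identify $J[2]$ with $G$ by sending the class of $(\rho,0)-(b,0)$ to $e_\rho$. The Weil pairing becomes $v\cdot v'$. We write $J^a=J_{b,ad}$, and denote by $\partial$ the Kummer map and by $\Sel(J)\subset\HH^1(k,G)$ the $2$-Selmer group. Since $C(k)\neq\emptyset$, the Cassels--Tate pairing $\langle\ ,\ \rangle$ is alternating \cite{PS99}.

A general point of $J$ is $[p_1+p_2-K_C]$, and $\partial$ sends it to $q(\theta)q(b)$, where $q=(t-t(p_1))(t-t(p_2))$; see \cite{Sch95}. Hence the $2$-covering $Y_{b,d}$ of $J$ with class $\delta$ is given birationally by $\delta u^2=q(\theta)q(b)$, with the sign of the norm of $u$ fixed. The coordinate $u$ defines a dominant $G$-equivariant rational map
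\[
\varphi\colon Y_{b,d}\dashrightarrow X.
\]

\begin{lem}\label{lines}
Over $\bar k$, the pullback under $\varphi$ of each line of $X$ is a translate of the theta divisor.
\end{lem}

\begin{proof}
Identify $Y_{b,d}\to J$ with $[2]\colon J\to J$, and let $\Theta=C-(b,0)$. The map $X\to\PP^2$, $u\mapsto q_u$, is the quotient by $G$. It is \'etale over the generic point of the conic of perfect squares, whose preimage is the union of the $16$ lines.

The preimage of this conic in $\mathrm{Sym}^2C$ consists of the diagonal, with multiplicity one, and the curve contracted in $J$. The diagonal maps onto $[2]\Theta$, whose preimage under $[2]$ is $\sum_{v\in G}(\Theta+v)$. So this divisor is the pullback of the sum of the lines. The lemma follows by equivariance.
\end{proof}

If $g\in\Gamma$ acts trivially on $G$, define $T_g\in\End(G)$ by $T_g(2x)=gx-x$ for $x\in J[4]$. Thus $\partial(v)(g)=T_gv$ for $v\in G$. Twisting $J$ by $a$ adds to $T_g$ the scalar $\chi_a(g)$, where $\chi_a\colon\Gamma\to\F_2$ is the character of $k(\sqrt a)$. If $g$ fixes $\sqrt{-1}$, then it preserves the Weil pairing on $J[4]$, so $T_g$ is self-adjoint.

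\subsection{Number fields}

Let $L$ be generated over $k$ by $\sqrt{-1}$, the roots $\rho$ of $P$ and the numbers $\sqrt{\delta(\rho)}$. Let $S$ be a finite set of places containing those above $2$ and $\infty$, outside which $P$ is integral with separable reduction and $\delta$ is a unit. Then $L/k$ is unramified outside $S$. Hilbert symbols and quadratic residue symbols take values in $\F_2$.

\begin{lem}\label{cft}
Let $F/k$ be a finite Galois extension unramified outside a finite set $\Sigma\supset S$. Let $g\in\Gal(F/k)$ and $a_v\in k_v^\times$, $v\in\Sigma$, satisfy
\[
\sum_{v\in\Sigma}(c,a_v)_v=\chi_c(g)\qquad\text{for all }c\in k^\times\cap F^{\times2}.
\]
Then there are a prime $\ell\notin\Sigma$ with Frobenius conjugate to $g$ and an element $a\in k^\times$ such that $a\in a_vk_v^{\times2}$ for $v\in\Sigma$, and $\ell$ is the only prime outside $\Sigma$ at which $a$ has odd valuation.
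\end{lem}

\begin{proof}
Let $F'$ be the maximal multiquadratic extension of $k$ unramified outside $\Sigma$. The left-hand side defines an element $g'\in\Gal(F'/k)$ which agrees with $g$ on $F\cap F'$. By Chebotarev's theorem there is a prime $\ell\notin\Sigma$ with Frobenius conjugate to $(g,g')$ in $FF'$. Consider the id\`ele equal to $a_v$ on $\Sigma$, to a uniformiser at $\ell$, and to $1$ elsewhere. It has trivial Artin symbol in $F'$. By class field theory it is the product of a principal id\`ele $a$, a square, and a unit id\`ele supported outside $\Sigma$.
\end{proof}

The next lemma extends the computation in the proof of \cite[Proposition 3.4]{MS}.

\begin{lem}\label{local}
Let $w\notin S$, let $\rho\in O_w$ be a root of $P$, and suppose that $n=\val_w(b-\rho)>0$.

{\rm(i)} If $\delta(\rho)$ is a square in $k_w$, or $n$ is even, then $Y_{b,d}(k_w)\neq\emptyset$ for some $d\in O_w^\times$.

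{\rm(ii)} Let $n=1$ and $d\in O_w^\times$. An unramified class $\eta$ lies in $\partial J_{b,d}(k_w)$ if and only if $\eta(\rho)$ is a square. These classes form a subgroup of index $2$ in $\partial J_{b,d}(k_w)$.

{\rm(iii)} Let $n=1$ and $d\in O_w^\times$. Some element $g$ of the inertia group satisfies $T_gv=v_\rho e_\rho$ for all $v\in G$.
\end{lem}

\begin{proof}
For a unit $d$, the reduction of $C$ is irreducible with one node, of thickness $2n$. So the component group $\pi_0$ of the N\'eron model is $\Z/2n$. Frobenius acts on it by $1$ or $-1$ according as the node is split or not, and both cases occur as $d$ varies. On the regular model, $(\rho,0)$ and $(b,0)$ reduce to the middle component of the chain over the node. The other Weierstrass points reduce to the main component. Hence $G\to\pi_0$ is $v\mapsto nv_\rho$.

The unramified part of $\HH^1(k_w,J)$ is $\HH^1(\F_w,\pi_0)=\pi_0/(\Frob_w-1)$ by \cite[Proposition I.3.8]{Mil}. An unramified class $\eta$ maps to $0$ in this group if $\eta(\rho)$ is a square, and to the class of $n$ otherwise. This gives (i), on taking a non-split node when $n$ is even. It also gives (ii), because $\partial J(k_w)$ and $\HH^1_{\rm nr}(k_w,G)$ have the same order.

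By the Picard--Lefschetz formula, a generator of tame inertia acts on the $2$-adic Tate module by $x\mapsto x\pm2n\langle x,\lambda\rangle\lambda$. The vanishing cycle $\lambda$ reduces to $e_\rho$ modulo $2$, which gives (iii).
\end{proof}

\section{Projective geometry of universal torsors}\label{S2}

Assume from now on that $X(\bA_k)^{\Br}\ne\emptyset$. We use three facts from descent theory \cite{CS87}. There is a universal torsor $\T\to X$ with $\T(\bA_k)\ne\emptyset$. The image of $\T(\bA_k)$ lies in $X(\bA_k)^{\Br}$. The Brauer group of a smooth compactification of $\T$ consists of constant classes.

\subsection{Secant lines}

The ring $\bar k[\T]$ is the Cox ring of $X_{\bar k}$. It is generated by the sections $x_l$ cutting out the $16$ lines $l$ \cite{BP}. Their span is $\Gamma$-stable, so it gives an embedding, defined over $k$, of the $8$-dimensional variety $\T$ in a $16$-dimensional vector space $V$.

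\begin{prop}\label{secant}
The addition map $\T\times\T\to V$ is dominant. Its general fibre consists of two points $(y,y')$ and $(y',y)$.
\end{prop}

\begin{proof}
We work over $\bar k$, with the closure $\overline\T$ of $\T$ in $V$. Each pencil of conics on $X$ has four singular fibres $l+l'$. The four products $x_lx_{l'}$ are pairwise non-proportional elements of a $2$-dimensional space. So any three of them satisfy a linear relation with non-zero coefficients. These relations are quadratic forms $f$ vanishing on $\overline\T$. For $x\in V$, let $N(x)$ be the space of vectors orthogonal to $x$ for all these forms.

If $x=y+y'$ with $y,y'\in\overline\T$, then $y-y'\in N(x)$, so $y\in x/2+N(x)$. Consider the open set of those $x$ for which $\dim N(x)\le1$ and some $f(x)\neq0$. For such $x$, the form $f$ has at most two zeros on $x/2+N(x)$. Thus the fibre over $x$ has at most two points, and $y\ne y'$ at each of them. Since $\dim(\overline\T\times\overline\T)=\dim V$, it suffices to find one point of this open set with non-empty fibre.

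Let $l_1+l_2+l_3+l_4$ be a hyperplane section which is a quadrangle of lines, in cyclic order. Contract the disjoint lines $l_1,l_3$ and pull back an ample class. The result has degree zero on $l_1,l_3$ and positive degree on the other lines. Under the corresponding one-parameter subgroup of the N\'eron--Severi torus, a general point of $\T$ tends to a point $y\in\overline\T$ whose non-zero coordinates are exactly those at $l_1,l_3$. Define $y'$ in the same way from $l_2,l_4$, and put $x=y+y'$. Let $z\in N(x)$.

A line $l$ outside the quadrangle meets one of its sides, say $l_1$. The lines $l_2,l_4$ are not contained in fibres of the pencil $|l+l_1|$, so at least two singular fibres contain no $l_i$. The relation between these two fibres and $l+l_1$ gives $x_{l_1}z_l=0$. Hence $z_l=0$.

In the same way, the pencil $|l_i+l_{i+1}|$ gives $x_{l_i}z_{l_{i+1}}+x_{l_{i+1}}z_{l_i}=0$, and also a form $f$ with $f(x)\neq0$. So $z$ is determined by $z_{l_1}$, and $x$ is the required point.
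\end{proof}

The line through two general points $u,u'$ of $X$ lies on exactly one quadric $Q_b$, namely the one with $b=\Phi_1(u,u')/\Phi_0(u,u')$. This is a symmetric rational function on $\T\times\T$. By Proposition \ref{secant} we can write it as
\[
b=b_0(x)/b_1(x),\qquad x=y+y',
\]
with coprime polynomials $b_0,b_1\in k[V]$. For $x\in V(k)$ in a suitable dense open set, the pair $\{y,y'\}$ is $\Gamma$-stable. Therefore
\begin{equation}\label{kline}
Q_{b(x)}\ \text{ is smooth and contains a line defined over }k.
\end{equation}

\subsection{Tangent lines}\label{tangent}

Let $Z$ be a smooth dense open subset of the double cover $s^2=q_u(b)$ of $X\times\mathbb A^1$. We fix the scaling of $u$ by a linear form, and shrink $Z$ as needed.

The resultant of $(t-b)P(t)$ and $q_u(t)$ is $q_u(b)\mathrm N_{A/k}(\delta u^2)$, a square in $k(Z)$. So $(t-b)P(t)$ has square norm in the quadratic algebra $k(Z)[t]/(q_u)$. By Hilbert's Theorem 90 there are $D\in k(Z)^\times$ and $y(t)\in k(Z)[t]$ with
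\begin{equation}\label{D}
y(t)^2\equiv D\,(t-b)P(t)\pmod{q_u(t)}.
\end{equation}
This defines a point of $J_{b,D}$ with Kummer class $q_u(\theta)q_u(b)=\delta(us)^2$. After shrinking $Z$, we obtain the following for every extension $K/k$:
\begin{equation}\label{lift}
\text{if }z=(u,b,s)\in Z(K),\text{ then }u\text{ is the image under $\varphi$ of a point of }Y_{b,D(z)}(K).
\end{equation}
By \cite[Theorem 2.2 and its proof]{MS}, the projectivised tangent bundle of $X$ is birational to $Z$. Under this equivalence, a line tangent to $X$ at $u$ and contained in $Q_b$ goes to a point $(u,b,s)$.

Blow up the diagonal of $\T\times\T$. The exceptional divisor is the projectivised tangent bundle of $\T$, so a suitable dense open subset $E$ of it has a dominant morphism to $Z$. Secant lines specialise to tangent lines, so the function $b(y+y')$ restricts on $E$ to the coordinate $b$ of $Z$. Since $E$ is stably birational to $\T$, its unramified Brauer group consists of constant classes.

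Write $b_1(y+y')=\varepsilon^mh$, where $\varepsilon$ is a local equation of $E$ and $h$ is invertible along $E$; this is possible after shrinking $E$.

\begin{lem}\label{near}
Let $e\in E(k_v)$. There is a non-empty open subset of $V(k_v)$ on which $b(x)$ is as close to $b(e)$ as we wish, and $b_1(x)\in h(e)k_v^{\times2}$.
\end{lem}

\begin{proof}
By the implicit function theorem, there are $k_v$-points $(y,y')$ of the blow-up arbitrarily close to $e$ at which $\varepsilon$ is a non-zero square. Take a small neighbourhood of $y+y'$.
\end{proof}

\subsection{The Brauer group}

\begin{lem}\label{manin}
Suppose that $Y=Y_{b,d}$ has an adelic point whose image under $\varphi$ is defined and lifts to $\T$. Then $\langle\delta,\beta\rangle=0$ for every $\beta\in\B\cap\Sel(J_{b,d})$.
\end{lem}

\begin{proof}
The differences of lines generate the root lattice $N\subset\Pic X_{\bar k}$ of type $D_5$. It is the sublattice of vectors with even sum in a lattice $N'\cong\Z^5$. The basis vectors of $N'$ are half the differences of the two pencils of conics on the five singular quadrics $Q_\rho$. These two pencils are defined over $k(\rho,\sqrt{\delta(\rho)})$ \cite[\S2]{MS}. Thus $N'$ is the sum, over the field factors of $A$, of the modules induced from $\Z$ twisted by the quadratic character of $\delta$. The difference between a line and its translate by $v\in G$ reduces to $v$ in $N'/2=\F_2^5$. So, by Lemma \ref{lines}, $\varphi^*$ restricts to reduction modulo $2$:
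\[
N\longrightarrow G=J[2]\subset\Pic^0Y_{\bar k}.
\]

If $\Z(\chi)$ is the twist of $\Z$ by a non-trivial quadratic character $\chi$, then its first cohomology is $\Z/2$, and the generator reduces to $\chi$ modulo $2$. By Shapiro's lemma, $\beta$ therefore lifts to $\HH^1(k,N')$. The image of the lift in $\HH^1(k,N'/N)$ is the norm of $\beta$, which is trivial. So $\beta$ lifts to $\HH^1(k,N)$.

The map $\Br(X)\to\HH^1(k,\Pic X_{\bar k})$ is surjective, as $k$ is a number field. We obtain $\mathcal A\in\Br(X)$ such that $\varphi^*\mathcal A\in\Br_1(Y)$ and $\beta$ have the same image in $\HH^1(k,\Pic Y_{\bar k})$. By Manin's formula \cite[Theorem 6.2.3]{Sko01}, $\langle\delta,\beta\rangle$ is the sum of the local invariants of $\varphi^*\mathcal A$ at any adelic point of $Y$. This sum is zero at the given point, since its image lies in $X(\bA_k)^{\Br}$.
\end{proof}

\section{Main results}\label{S3}

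\subsection{Auxiliary primes}

Enlarge $S$ so that the following hold for all $v\notin S$.
\begin{itemize}
\item The map $\T(k_v)\to X(k_v)$ is surjective.
\item There is $u\in X(O_v)$ such that the reduction of $q_u$ is separable of degree $2$ and prime to $P$.
\item The polynomials $b_0,b_1$ are integral at $v$, and $b_1$ takes a unit value on $V(O_v)$.
\end{itemize}
This is possible by Lang's theorem, the Lang--Weil estimates and Hensel's lemma.

Consider the pairs $(g,\rho)$ in which $g\in\Gal(L/k)$ fixes both $\rho$ and $\sqrt{\delta(\rho)}$. For each pair choose a prime $w\notin S$ and a prime of $L$ above it with Frobenius $g$. Then $\rho$ gives a root $\rho_w\in O_w$, and $\delta(\rho_w)$ is a square. These are the admissible local conditions of \cite[\S3.1]{MS}. Choose two further primes $w_1,w_2$ in the same way, with $g=1$. We take all these primes distinct, and call their set $W$.

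\begin{lem}\label{W}
Let $\eta\in\HH^1(k,G)$ become trivial over $L$. If $\eta(\rho_w)$ is a square for all $w\in W\setminus\{w_1,w_2\}$, then $\eta\in\B$. Conversely, every $\eta\in\B$ is trivial over $L$, and $\eta(\rho_w)$ is a square for all $w\in W$.
\end{lem}

\begin{proof}
The assumption says that, for each $\rho$, the character of $\Gal(L/k(\rho))$ defined by $\eta(\rho)$ vanishes on the kernel of the character defined by $\delta(\rho)$. So it is trivial or equal to that character. The converse is clear.
\end{proof}

\subsection{An everywhere locally soluble 2-covering}

\begin{prop}\label{b}
There are $b\in k$ with $P(b)\neq0$ and $d_0\in k^\times$ such that

{\rm(i)} $\val_w(b-\rho_w)=1$ and $\val_w(d_0)$ is even, for all $w\in W$;

{\rm(ii)} $Y_{b,d_0}$ has an adelic point whose image under $\varphi$ is defined and lifts to $\T$.
\end{prop}

\begin{proof}
\emph{Local points.} For $v\in S$ choose any $e_v\in E(k_v)$. For $w\in W$ take $u\in X(O_w)$ as in the second condition on $S$, and $b\in O_w$ with $\val_w(b-\rho_w)=1$. Then $q_u(b)$ is congruent to $q_u(\rho_w)=\delta(\rho_w)u(\rho_w)^2$, so it is a square unit. After a small perturbation, $(u,b,\sqrt{q_u(b)})$ is the image of a point $e_w\in E(k_w)$, because $u$ lifts to $\T$ and $\T\to X$ is smooth. The polynomial $(t-b)P(t)$ is a unit in the \'etale algebra $O_w[t]/(q_u)$. So $D(e_w)$ has even valuation, by \eqref{D}.

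Apply Harari's formal lemma \cite[Corollaire 2.6.1]{Hari} to the finitely many classes $(c,Dh)\in\Br(E)$ with $c\in k^\times\cap L^{\times2}$. Since $E$ has no non-constant unramified Brauer classes, we obtain a finite set $S'\supset S\cup W$ and further points $e_v\in E(k_v)$ such that
\begin{equation}\label{formal}
\sum_{v\in S'}\big(c,D(e_v)h(e_v)\big)_v=0\qquad\text{for all }c\in k^\times\cap L^{\times2}.
\end{equation}

\emph{The choice of $b$.} Fix a prime $v_0\notin S'$ which splits completely in $L$. The complement of a closed subset of codimension at least $2$ in affine space satisfies strong approximation off any one place \cite[Proposition 3.6]{CX}. We apply this to $V\setminus\{b_0=b_1=0\}$. It gives $x\in V(k)$ satisfying \eqref{kline}, lying in the open set of Lemma \ref{near} for each $v\in S'$, and such that $b_0(x),b_1(x)$ are coprime integers at every place outside $S'\cup\{v_0\}$. Put $b=b(x)$.

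\emph{Local twists.} We now choose $d_v\in k_v^\times$ with $Y_{b,d_v}(k_v)\ne\emptyset$. For $v\in S'$ take $d_v=D(e_v)$. Since $b$ is close to $b(e_v)$, statement \eqref{lift} gives a point of $Y_{b,d_v}(k_v)$ above the image of $e_v$ in $X$. This image lifts to $\T$. At $v_0$ the class $\delta$ is trivial, and we take $d_{v_0}=1$.

At any other place $v$ we can take $d_v\in b_1(x)O_v^\times$. Indeed, if $b$ is not congruent to a root of $P$, then $y^2=(b_1(x)t-b_0(x))P(t)$ has good reduction and $\delta$ is unramified. Otherwise $b_1(x)$ is a unit, and $n=\val_v(b-\rho)>0$ for a root $\rho\in O_v$. The form defining $Q_b$ is then the orthogonal sum of a form of rank $1$ and valuation $n$, and a unimodular form of rank $4$ and discriminant $\delta(\rho)$. It has Witt index $2$ by \eqref{kline}. If $n$ is odd, the form of rank $4$ must be hyperbolic, so $\delta(\rho)$ is a square. In all cases Lemma \ref{local}(i) applies.

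\emph{The choice of $d_0$.} Let $\Sigma$ contain $S'$, $v_0$ and all places at which $b_1(x)$ or $P(b)$ is not a unit. Let $c\in k^\times\cap L^{\times2}$. The symbol $(c,d_vb_1(x))_v$ vanishes for $v\in\Sigma\setminus S'$, and equals the corresponding term of \eqref{formal} for $v\in S'$. By the product formula for $(c,b_1(x))$, we get $\sum_{v\in\Sigma}(c,d_v)_v=0$.

Lemma \ref{cft}, with $F=L$ and $g=1$, now gives $d_0$ with the classes $d_v$ on $\Sigma$. Outside $\Sigma$, the Jacobian $J_{b,d_0}$ has good reduction except at one prime, where $\delta$ is trivial. So $Y_{b,d_0}$ is everywhere locally soluble. Outside $S$, all local points of $X$ lift to $\T$.
\end{proof}

\subsection{Proofs of Theorems A, B and C}

The following theorem is proved in Section \ref{S4}.

\begin{theo}\label{twist}
Let $b,d_0$ satisfy condition {\rm(i)} of Proposition \ref{b}, and let $\delta\in\Sel(J_{b,d_0})$. There is $d\in k^\times$, with $d/d_0$ a square at all places of $S$, such that $J=J_{b,d}$ has the following properties. The map $\partial$ is injective on $J(k)[2]$, and $\delta\in\Sel(J)$. If $\delta$ is orthogonal to $\B\cap\Sel(J)$, then the kernel of the Cassels--Tate pairing on $\Sel(J)$ is $\partial(J(k)[2])\oplus\langle\delta\rangle$.
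\end{theo}

\begin{proof}[Proof of Theorem C]
Take $b,d_0$ from Proposition \ref{b} and $d$ from Theorem \ref{twist}. Put $J=J_{b,d}$ and $Y=Y_{b,d}$. The covering $Y$ is everywhere locally soluble and is isomorphic to $Y_{b,d_0}$ at the places of $S$. So Lemma \ref{manin} applies, and $\delta$ is orthogonal to $\B\cap\Sel(J)$.

The surjection $\Sel(J)\to\Sel_{2^\infty}(J)[2]$ has kernel of order $|J(k)[2]|$, so its kernel is $\partial(J(k)[2])$. Hence the kernel of the pairing on $\Sel_{2^\infty}(J)[2]$ has dimension one and is spanned by $\delta$.

Let $r$ be the corank of $\Sel_{2^\infty}(J)$. The quotient of this group by its maximal divisible subgroup is finite and has a non-degenerate alternating pairing, so it has the form $N\oplus N$. The kernel above therefore has dimension $r+2\dim(2N)[2]$, and it contains the $2$-torsion of the divisible subgroup. Thus $r=1$ and $\delta$ lies in the divisible subgroup.

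The kernel of $\Sel_{2^\infty}(J)\to\HH^1(k,J)$ is $J(k)\otimes\Q_2/\Z_2$. It contains $\delta$ exactly when $J(k)$ is infinite.
\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose that $X(\bA_k)^{\Br}\neq\emptyset$. If $X$ has no $k$-line, then Theorem C and $(\mathrm R_k)$ give $Y(k)\ne\emptyset$, so $X(k)\ne\emptyset$ by the Lang--Nishimura lemma. Thus $X$ has a $k$-point in all cases, and density follows from \cite{SS91}.
\end{proof}

\begin{proof}[Proof of Theorem B]
We recall the reduction of \cite[\S3.5]{Wit07}, to make clear that it does not change $k$. Hyperplane sections of a smooth intersection of two quadrics in $\PP^n$, $n\ge5$, have isolated singularities, so they are geometrically integral. If the variety is everywhere locally soluble, then weak approximation in a general pencil and the Lang--Weil estimates give a smooth, everywhere locally soluble hyperplane section over $k$. This reduces the theorem to $n=5$.

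For $n=5$, diagonalise the two forms over $\bar k$. The characteristic polynomial of the section by a hyperplane $(h_i)$ takes the values $h_i^2$, up to non-zero constants, at the six singular quadrics. It is thus the generic quintic over an extension of $2$-power degree, and so it is irreducible. By Bertini's theorem and Hilbert's irreducibility theorem with weak approximation, we can choose the section so that $P$ is irreducible. Then $\B=\langle\delta\rangle$, so its Brauer group is trivial and Theorem A applies.
\end{proof}

\section{Quadratic twists}\label{S4}

Fix $b$ as in Theorem \ref{twist}. Let $\Sigma_0$ consist of $S$ and the places at which $P(b)$ is not a unit; it contains $W$. We use two results of Morgan and Skorobogatov.

\medskip\noindent
\textbf{Parity} \cite[Lemma 4.2 and the proof of Proposition 4.3]{MS}. The parity of $\dim\Sel(J_{b,d})$ depends only on the classes of $d$ in $k_v^\times/k_v^{\times2}$, $v\in\Sigma_0$. It changes if, at a single $w\in W$, one class of even valuation is replaced by the other.

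\medskip\noindent
\textbf{Variation of the pairing} \cite[Proposition 4.5]{MS}. Let $\xi,\xi'$ be cocycles representing elements of $\Sel(J)$, and let $K\supset L$ be a finite Galois extension of $k$ over which they vanish. There is a cochain $\psi_{\xi,\xi'}\colon\Gamma\to\F_2$ with coboundary $(g,h)\mapsto\xi(g)\cdot g\xi'(h)$. Its restriction to $\Gamma_K$ is a homomorphism invariant under conjugation by $\Gamma$. Let $F\supset K$ be a finite Galois extension through which it factors. Suppose that $a$ is a square on $S$, at the bad places of $J$ and at the places ramified in $F$, and that the primes $\ell$ ramified in $k(\sqrt a)$ split completely in $K$. Then $\xi,\xi'\in\Sel(J^a)$, and
\begin{equation}\label{variation}
\langle\xi,\xi'\rangle_{J^a}=\langle\xi,\xi'\rangle_J+\sum_\ell\psi_{\xi,\xi'}(\Frob_\ell).
\end{equation}

\subsection{Prescribing residue symbols}

Put $\Delta=\Gal(L/k)$. Let $\Sigma\supset\Sigma_0$ be a finite set of places such that the ring of $\Sigma$-integers of $L$ is principal. For each prime $\p$ of this ring which is completely split over $k$, fix a generator $\pi(\p)$.

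\begin{lem}\label{symbols}
Let $\mathcal P_1,\dots,\mathcal P_N$ be sets of such primes, each of positive upper Dirichlet density. One can choose $\p_i\in\mathcal P_i$, above distinct primes of $k$, so that the symbols
\[
c_{ij}^\sigma=\Big[\frac{\sigma\pi(\p_j)}{\p_i}\Big],\qquad j<i,\quad\sigma\in\Delta,
\]
take any prescribed values.
\end{lem}

\begin{proof}
A prime $\p$ divides $\mathcal P_i$ into $2^{|\Delta|}$ parts, according to the symbols of the conjugates of $\pi(\p)$. Call $\p$ bad for $\mathcal P_i$ if one of the parts has density zero. For primes $\p$ above distinct primes of $k$, all the extensions $L(\sqrt{\sigma\pi(\p)})$ are independent, as their ramification shows. So if $m$ such primes are bad, Chebotarev's theorem bounds the upper density of $\mathcal P_i$ by $(1-2^{-|\Delta|})^m$. Hence only finitely many primes are bad.

Choose $\p_1\in\mathcal P_1$ which is bad for none of the sets. Replace $\mathcal P_2,\dots,\mathcal P_N$ by the prescribed parts, and continue by induction.
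\end{proof}

\subsection{The 2-Selmer group}

Call a finite Galois extension $K/k$ containing $L$ \emph{good} if the operators $T_g$, $g\in\Gamma_K$, generate $\End(G)$ as an algebra with unit. This does not depend on the twist $J=J_{b,d}$. The field $L$ is good. Indeed, by Lemma \ref{local}(iii) the inertia groups above $W$ give the operators $v\mapsto v_\rho e_\rho$ for all $\rho$. Their products give $v\mapsto v_{\rho'}e_\rho$ for $\rho\ne\rho'$, and together these span $\End(G)$.

Let $\Sel(J)_K$ be the group of Selmer classes which become trivial over $K$, and put
\[
\epsilon(J,K)=\dim\Sel(J)-\dim G^\Gamma-\dim\Sel(J)_K\pmod 2.
\]

\begin{prop}\label{selmer}
Let $J=J_{b,d}$, let $K$ be good, let $\Sigma$ be a finite set of places, and let $F/k$ be a finite Galois extension. There is $a\in k^\times$ with the following properties.

{\rm(i)} The element $a$ is a square on $\Sigma$. The primes ramified in $k(\sqrt a)$ split completely in $K$, and each Frobenius class in $\Gal(F/k)$ occurs an even number of times among them.

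{\rm(ii)} The Kummer map $\partial$ of $J^a$ is injective on $G^\Gamma$, and
\[
\Sel(J^a)=\partial(G^\Gamma)\oplus\Sel(J)_K\oplus\langle\eta\rangle .
\]
If $\epsilon(J,K)=0$, then $\eta=0$. If $\epsilon(J,K)=1$, then the values of $\eta$ on the inertia groups of the primes in {\rm(i)} generate $G$.

{\rm(iii)} If $K=L$ and $d$ has even valuation on $W$, then $\eta$ is unramified at $w_1$ or at $w_2$.
\end{prop}

\begin{proof}
\emph{Step 1: the primes.} Enlarge $\Sigma$ so that it is as in the previous subsection and contains the bad places of $J$ and the places ramified in $FK$. Let $H\subset\HH^1(k,G)$ be the finite group of classes unramified outside $\Sigma$. Enlarge $F$ so that it contains $K(J[4])$ and trivialises $H$.

For $\tau\in\Gal(F/K)$, consider the primes $\p$ of $L$ lying below a prime of $F$ whose Frobenius over $k$ is $\tau$. They have positive density. Choose a subset $\mathcal P_\tau$ of positive upper density on which two sets of data are constant: the square classes of $\pi(\p)$ at the places above $\Sigma$, and the symbols $[\sigma\pi(\p)/\p]$ for $\sigma\neq1$.

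Let $n$ be a large even integer. We take $n$ primes from each $\mathcal P_\tau$, obtaining $\p_1,\dots,\p_N$ above distinct primes $\ell_1,\dots,\ell_N$ of $k$. Let $\tau(i)$ be the type of $\p_i$, and put
\[
\pi_i=\pi(\p_i),\qquad a=\prod_{i=1}^N\mathrm N_{L/k}(\pi_i).
\]
Property (i) holds because $n$ is even.

Define $c^\sigma_{ij}=[\sigma\pi_j/\p_i]$ for all $i,j,\sigma$, with the convention $c^1_{ii}=0$. By reciprocity, $c_{ij}^\sigma+c_{ji}^{\sigma^{-1}}$ is the sum of the Hilbert symbols $(\sigma\pi_j,\pi_i)$ above $\Sigma$. This depends only on $\sigma,\tau(i),\tau(j)$. It is zero if $\sigma=1$ and $\tau(i)=\tau(j)$, because $\sqrt{-1}\in L$. We may therefore fix constants $\gamma^\sigma_{\tau\tau'}$ satisfying the same relations, with $\gamma^\sigma_{\tau(i)\tau(i)}=c^\sigma_{ii}$, and write
\[
c_{ij}^\sigma=\gamma^\sigma_{\tau(i)\tau(j)}+x^\sigma_{ij},\qquad x^\sigma_{ii}=0,\qquad x^\sigma_{ij}=x^{\sigma^{-1}}_{ji}.
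\]
By Lemma \ref{symbols}, every array $x=(x_{ij}^\sigma)_{j<i}$ comes from some choice of primes. We shall average over $x$.

\medskip
\emph{Step 2: the equations.} A class unramified outside $\Sigma\cup\{\ell_1,\dots,\ell_N\}$ has a unique expression
\[
\eta=\eta_0+\sum_{j=1}^N\cores_{L/k}(\pi_j\otimes r_j),\qquad \eta_0\in H,\quad r=(r_j)\in G^N,
\]
where $r_j$ is its residue at $\p_j$. Its localisations on $\Sigma$ depend only on $\eta_0$ and on the sums $R_\tau=\sum_{\tau(j)=\tau}r_j$. The Selmer conditions on $\Sigma$ are the same for $J^a$ as for $J$.

At $\ell_i$, the Kummer class of $v\in G$ on $J^a$ is the sum of $a\otimes v$ and the unramified class with value $T_{\tau(i)}v$ at Frobenius. Its residue is $v$. These $16$ classes therefore make up the whole local Kummer image. Over $L$ we have $\eta=\eta_0+\sum_{j,\sigma}\sigma\pi_j\otimes\sigma r_j$. So the Selmer condition at $\ell_i$ is
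\[
\eta_0(\tau(i))+T_{\tau(i)}r_i+\sum_{j,\sigma}c_{ij}^\sigma(r_i+\sigma r_j)=0.
\]
Since $n$ is even, it can be rewritten as
\begin{equation}\label{eq}
\eta_0(\tau(i))+\sum_{\tau,\sigma}\gamma^\sigma_{\tau(i)\tau}\,\sigma R_\tau+T_{\tau(i)}r_i+\sum_{j\neq i,\,\sigma}x^\sigma_{ij}(r_i+\sigma r_j)=0.
\end{equation}

Call $r$ \emph{constant} if $r=(v,\dots,v)$ with $v\in G^\Gamma$. The class $\partial(v)$ has these residues. A Selmer class with $r=0$ is an element of $\Sel(J)$ vanishing on $\Gal(F/K)$. Hence the Selmer classes with constant $r$ form the group $\partial(G^\Gamma)\oplus\Sel(J)_K$. Its order
\[
\kappa=|G^\Gamma|\cdot|\Sel(J)_K|
\]
does not depend on $x$.

Let $\mathcal R$ be the group of pairs $(\eta_0,r)$ satisfying the Selmer conditions on $\Sigma$. It is the Selmer group of $J$ with no condition at the primes $\ell_i$, and the dual Selmer group is $\Sel(J)_K$. The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} gives
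\begin{equation}\label{GW}
|\mathcal R|=16^N\,|\Sel(J)_K|.
\end{equation}

\medskip
\emph{Step 3: the average.} Let $\mathcal R'\subset\mathcal R$ be a subset defined by a fixed condition on the localisations on $\Sigma$. We claim that, as $n\to\infty$:

(a) the mean number of Selmer classes in $\mathcal R'$ with non-constant $r$ is at most $2\kappa|\mathcal R'|/|\mathcal R|+o(1)$;

(b) the mean number of Selmer classes whose $r$ is non-constant and omits some value in $G$ is $o(1)$.

Detect the $i$-th equation \eqref{eq} by pairing it with $r'_i\in G$ and averaging the resulting sign over $r'_i$. Put $z_i=(r_i,r_i')\in G^2$, and let $\mathbf q(v,v')=v\cdot v'$. This is a non-degenerate $\Delta$-invariant quadratic form on $G^2$. For $j<i$, the total coefficient of $x_{ij}^\sigma$ in the exponent is $\mathbf q(z_i+\sigma z_j)$. After averaging over $x$, the mean in (a) is therefore
\begin{equation}\label{mean}
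16^{-N}\sum_{z}f(R,R')\,(-1)^{\sum_ir'_i\cdot T_{\tau(i)}r_i}.
\end{equation}
The sum is over the tuples $z$ with $r$ non-constant and $\mathbf q(z_i+\sigma z_j)=0$ for all $i\ne j$ and all $\sigma$. The sums $R'$ are formed from $r'$ as $R$ is from $r$. The function $f$ does not depend on $n$. It is a sum of signs, one for each $\eta_0$ with $(\eta_0,r)\in\mathcal R'$.

Let $\Omega$ be the set of values occurring at least twice in $z$. Then $\mathbf q$ vanishes on all sums of two elements of $\Delta\Omega$. So $\Delta\Omega$ lies in a coset of a totally singular subspace, and has at most $16$ elements. There are $O(N^{256}15^N)$ tuples with $|\Omega|\le15$, and they contribute $o(1)$. If $|\Omega|=16$, then $\Omega$ is a $\Delta$-stable coset of a maximal totally singular subspace $\Lambda$, and by maximality all the $z_i$ lie in $\Omega$. Conversely, every tuple in such a coset satisfies the conditions on $\mathbf q$.

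The cosets with $\Lambda=0\oplus G$ give only constant $r$, and are excluded. For any other coset, the proportion of tuples with constant $r$ is $o(1)$. Up to $o(1)$, then, \eqref{mean} is the sum over these other cosets $\Omega$ of the average of the summand over $\Omega^N$.

Expand $f$ in characters. The average over $\Omega^N$ becomes a fixed linear combination of products
\[
\prod_\tau\Big(\frac1{16}\sum_{(v,v')\in\Omega}(-1)^{v'\cdot T_\tau v+\lambda_\tau(v,v')}\Big)^n,
\]
with linear forms $\lambda_\tau$. Such a product tends to zero unless, for every $\tau$, the polar form of $v'\cdot T_\tau v$ vanishes on $\Lambda$. As $T_\tau$ is self-adjoint and $\Lambda=\Lambda^\perp$, this means that $\Lambda$ is stable under $T_\tau\oplus T_\tau$. Since $K$ is good, $\Lambda$ is then an $\End(G)$-submodule of $G^2$. So $\Lambda$ is $G\oplus0$ or the diagonal.

Each of these two subspaces has $|G^\Gamma|$ stable cosets. On each such coset $r$ is uniformly distributed in $G^N$, so the average is at most $16^{-N}|\mathcal R'|$ in absolute value. Together with \eqref{GW}, this proves (a).

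For (b), restrict \eqref{mean} to the tuples in which $r$ omits a value. If $\Lambda$ projects onto the first factor $G$, these form a proportion $o(1)$ of $\Omega^N$. If it does not, the restriction is vacuous, and we have just shown that the average tends to zero.

\medskip
\emph{Step 4: conclusion.} Put $\iota=|\Sel(J^a)|/\kappa$. The parity of the Selmer rank is the same for $J^a$ as for $J$, so $\log_2\iota\equiv\epsilon(J,K)$ modulo $2$. By (a), the mean of $\iota-1$ is at most $2+o(1)$.

If $\epsilon(J,K)=0$, then $\iota=1$ or $\iota\ge4$. So $\iota=1$ for some $x$, as required.

If $\epsilon(J,K)=1$, then $\iota=2$ outside a set of arrays of proportion at most $2/7+o(1)$. By (b), after removing a further proportion $o(1)$, the residues of every class with non-constant $r$ take all values in $G$. This proves (ii).

In the situation of (iii), impose on $\mathcal R$ the further condition of being unramified at $w_1$ and $w_2$. By Lemma \ref{local}(ii), this halves the local condition at each of the two primes. The dual Selmer group does not change. Indeed, its elements are trivial over $L$ and satisfy the Selmer conditions on $W\setminus\{w_1,w_2\}$. So they lie in $\B$ by Lemma \ref{W}, and then satisfy the Selmer conditions at $w_1,w_2$ as well. The new condition therefore defines a subgroup of index $4$, and exactly a quarter of $\mathcal R$ is ramified at both primes.

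Apply (a) to this quarter. The arrays for which $\iota=2$ and all $\kappa$ classes with non-constant $r$ ramify at both primes have proportion at most $1/2+o(1)$. Since $2/7+1/2<1$, we can satisfy (ii) and (iii) together.
\end{proof}

\subsection{The Cassels--Tate pairing}

\begin{proof}[Proof of Theorem \ref{twist}]
We twist $J_{b,d_0}$ several times. At each stage, $\Sigma$ contains $\Sigma_0$ and all places of bad reduction or ramification met so far.

Let $B_0=\B\cap\Sel(J_{b,d_0})$, with basis $\delta,\beta_1,\dots,\beta_m$, where $m\le2$. By Lemmas \ref{local}(ii) and \ref{W}, we have $B_0=\Sel(J_{b,d_0})_L$.

We first record an observation. Suppose that $a$ is a square on $\Sigma$, except possibly at one prime $w\in W$ unramified in $K$, where it has even valuation. Suppose also that the primes ramified in $k(\sqrt a)$ split completely in $K$. Then Lemma \ref{local}(ii) gives
\begin{equation}\label{same}
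\Sel(J^a)_K=\Sel(J)_K.
\end{equation}
If $w$ is unramified in $K$, Lemma \ref{cft} with $F=K$ and $g=1$ gives such an $a$ which is not a square at $w$. Twisting by it changes $\epsilon(J,K)$. We call this \emph{changing the parity at $w$}. All the twists below satisfy \eqref{same} for $K=L$, so the intersection of $\B$ with the Selmer group is always $B_0$.

\medskip
\emph{Step 1: the Selmer group.} Let $I\subset\Gamma_L$ be the closed subgroup generated by the inertia groups outside $\Sigma_0$. Call classes $\eta_1,\dots,\eta_j$ \emph{free} if they define a surjection $I\to G^j$. In that case the extension of $L$ which they cut out is good. Indeed, $I$ acts trivially on $J_{b,1}[4]$, and any element of $\Gamma_L$ can be multiplied by an element of $I$ so that all the $\eta_i$ vanish on it.

We claim that some twist $J$ satisfies
\begin{equation}\label{shape}
\Sel(J)=\partial(G^\Gamma)\oplus B,\qquad B=B_0\oplus\langle\eta_1,\dots,\eta_m\rangle,
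\end{equation}
with $\partial$ injective on $G^\Gamma$ and $\eta_1,\dots,\eta_m$ free.

Changing the parity at $w_1$ if necessary, arrange that $\epsilon(J,L)$ is $0$ if $m=0$, and $1$ otherwise. Then apply Proposition \ref{selmer} with $K=L$. This proves the claim for $m\le1$.

For $m=2$ it gives a free class $\eta_1$, unramified at some $w\in\{w_1,w_2\}$. Let $K$ be the extension of $L$ cut out by $\eta_1$. If $\partial(v)$ is trivial over $K$, then $T_gv=0$ for all $g\in\Gamma_K$, so $v=0$ because $K$ is good. Hence $\Sel(J)_K=B_0\oplus\langle\eta_1\rangle$ and $\epsilon(J,K)=0$. Change the parity at $w$ and apply Proposition \ref{selmer} with this $K$. We obtain a class $\eta_2$ whose values on the new inertia groups generate $G$. As $\eta_1$ vanishes on these groups, the pair is free. This proves the claim.

\medskip
\emph{Step 2: the cochains.} Let $K$ now be the extension of $L$ cut out by $\eta_1,\dots,\eta_m$. As above, $\Sel(J)_K=B$ and $\epsilon(J,K)=0$. Consider the cochains
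\[
\psi_{\delta,\eta_j},\qquad\psi_{\beta_i,\eta_j},\qquad\text{and }\ \psi_{\eta_1,\eta_2}\ \text{ if }m=2.
\]
We show that their restrictions to $\Gamma_K\cap[\Gamma,\Gamma]$ are linearly independent. If the images of $g,h\in\Gamma$ in $\Gal(K/k)$ commute, then
\[
\psi_{\xi,\xi'}([g,h])=\xi(g)\cdot g\xi'(h)+\xi(h)\cdot h\xi'(g).
\]
Take first $g,h\in I$. The cochains of the first two kinds vanish on $[g,h]$, whereas $\psi_{\eta_1,\eta_2}([g,h])$ can be made non-zero, by freeness. So a linear relation must have the form $\sum_j\psi_{\xi_j,\eta_j}=0$ with $\xi_j\in B_0$.

Suppose that some $\xi_j\ne0$. Then $\xi_j(\rho)$ is a non-square in $k(\rho)$ for some root $\rho$. So there is $g\in\Gamma$ which fixes $\rho$ and satisfies $\xi_j(g)\cdot e_\rho=1$. Choose $h\in I$ with $\eta_j(h)=e_\rho$ and $\eta_i(h)=0$ for $i\ne j$. The images of $g$ and $h$ in $\Gal(K/k)$ commute, because $g$ fixes $e_\rho$. The relation takes the value $1$ on $[g,h]$, a contradiction.

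\medskip
\emph{Step 3: the pairing.} By Step 2 we can choose $g_0\in\Gamma_K\cap[\Gamma,\Gamma]$ on which these cochains take any prescribed values. Let $F\supset K$ be a finite Galois extension through which they factor, and add its ramified places to $\Sigma$. All quadratic characters vanish on $g_0$. So Lemma \ref{cft} gives $a_0$, a square on $\Sigma$, such that $k(\sqrt{a_0})$ ramifies at a single prime, whose Frobenius in $F$ is conjugate to $g_0$.

By \eqref{same} and the parity result, $\Sel(J^{a_0})_K=B$ and $\epsilon(J^{a_0},K)=0$. Apply Proposition \ref{selmer} to $J^{a_0}$, $K$ and $F$. We obtain a twist $J'=J^{a_0a}$ which again satisfies \eqref{shape}, with the same $B$. In \eqref{variation}, the contributions of the primes ramified in $k(\sqrt a)$ cancel in pairs. Hence, for each of the pairs in Step 2,
\[
\langle\xi,\xi'\rangle_{J'}=\langle\xi,\xi'\rangle_J+\psi_{\xi,\xi'}(g_0).
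\]

Choose $g_0$ so that, on $J'$, the matrix $(\langle\beta_i,\eta_j\rangle)$ is the identity and all the values $\langle\delta,\eta_j\rangle$ and $\langle\eta_i,\eta_j\rangle$ are zero. The pairing is then non-degenerate on the span of the $\beta_i$ and $\eta_j$, whatever the values $\langle\beta_i,\beta_j\rangle$ are. Its kernel on $\Sel(J')$ contains $\partial(G^\Gamma)$. If $\delta$ is orthogonal to $B_0$, the kernel is exactly $\partial(G^\Gamma)\oplus\langle\delta\rangle$. All our twists were by squares on $S$, so $J'$ has the required properties.
\end{proof}

\end{document}
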